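\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Volume comparison and backward uniqueness]{Volume comparison and backward uniqueness for complete Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp Bishop-type inequality for the Gaussian volume of the final slice of a complete Ricci flow, assuming only a lower bound for the scalar curvature. If it is almost attained at one point and one scale, then the curvature is bounded in a backward parabolic neighborhood. This gives a backward pseudolocality theorem with no upper curvature bound among its hypotheses. It also shows that a noncollapsed flow of bounded curvature is determined by its final metric among all complete flows. In particular, a complete Ricci flow that is flat at some time is flat at all earlier times.
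\end{abstract}
\maketitle

\section{Introduction}

On a complete Ricci-flat manifold, balls have at most Euclidean volume by Bishop's inequality, and the curvature is bounded wherever the volume is almost Euclidean by a theorem of Anderson \cite{And}. One would like to have both statements for a time slice of a Ricci flow. The Ricci curvature of such a slice has no sign, so the information has to come from the past of the flow.\\

Several results in this direction are known for closed flows. Zhang \cite{Zha12}, Chen-Wang \cite{CW} and Bamler \cite[Theorem 8.1]{BamA} bounded the volume of balls from above, up to a constant factor. Bamler-Zhang \cite{BZ} proved a backward pseudolocality theorem under a two-sided bound for the scalar curvature. Bamler \cite[Theorem 2.47]{BamB} removed that bound by means of his structure theory: if a ball in the final slice has bounded curvature and volume bounded below, then the curvature is also bounded a short time earlier. Related to this, Kotschwar \cite{Kot} proved that two complete flows of bounded curvature that agree at the final time agree at all times.\\

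On noncompact manifolds the curvature of a complete flow need not be bounded. Chen \cite{Chen} asked whether Perelman's pseudolocality theorem \cite{Per} holds for all complete flows, and whether a complete flow that starts from $\mathbb{R}^n$ must be static. Both questions were recently answered affirmatively by Huang-Peng \cite{HP1,HP2}. Here we address the time-reversed problems. Does an almost Euclidean region in the final slice force regularity in its past, with no curvature bound assumed anywhere? Must a complete flow that ends at $\mathbb{R}^n$ be static? To our knowledge both were open, the first one even for closed flows. The forward arguments cannot simply be reversed, since Perelman's monotonicity formula bounds later entropies from below by earlier ones.\\

We build on an idea of Choi-Gao-Haslhofer-Sigal \cite{CGHS}. They observed that the basic estimates for heat flow on a time-dependent manifold involve the evolution of the metric only through a one-sided bound for the volume measure. For Ricci flow this is the bound $R\geq -C_0$. One is therefore free to run heat flow on families of metrics that are not Ricci flows at all. We apply this to a family that travels into the past of the given flow and then returns.\\

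Throughout, $M$ is a connected manifold of dimension $n\geq 2$. A Ricci flow $(M,g_t)_{t\in I}$ is smooth on $M\times I$, and is called complete if every $g_t$ is complete. We write $d_t$, $B_t$ and $dm_t$ for the distance, balls and volume measure of $g_t$. The \emph{Gaussian volume} of the slice $t=0$ is
\begin{equation}
\Theta(x,\sigma):=(4\pi\sigma)^{-n/2}\int_M e^{-d_0(x,y)^2/4\sigma}\,dm_0(y).
\end{equation}
This is an average of the volume ratios $m_0(B_0(x,r))/\omega_nr^n$ with respect to a probability density in $r/\sqrt\sigma$.

\begin{theorem}[volume comparison]\label{thm_vol}
Let $(M,g_t)_{t\in[-\sigma/4,0]}$ be a complete Ricci flow with $R\geq -C_0$, where $C_0\geq 0$. Then for every $x\in M$ we have
\begin{equation}\label{eq_main}
\Theta(x,\sigma)\leq e^{C_0\sigma/3}.
\end{equation}
If $C_0=0$, then equality holds if and only if the flow is the static Euclidean space.
\end{theorem}

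The constant $1/3$ is optimal, since $\Theta(x,\sigma)=1-R(x,0)\sigma/3+O(\sigma^2)$ on closed manifolds. We do not know whether a sharp bound also holds for individual balls. The next theorem is the counterpart of Anderson's theorem.

\begin{theorem}[backward pseudolocality]\label{thm_reg}
There is an $\eps=\eps(n)>0$ with the following property. Let $(M,g_t)_{t\in[-\sigma,0]}$ be a complete Ricci flow with $R\geq-\eps/\sigma$. If $\Theta(x,\sigma)\geq 1-\eps$ for some $x\in M$, then
\begin{equation}
|\Rm|\leq \frac{1}{\eps\sigma}\quad\textrm{on } B_t(x,\sqrt{\eps\sigma}),\quad\textrm{for all } t\in[-\eps\sigma,0].
\end{equation}
\end{theorem}

At small scales the scalar curvature hypothesis holds automatically. This leaves a statement in which only the final slice is constrained.

\begin{corollary}[regularity from the volume of balls]\label{cor_balls}
There is an $\eps'=\eps'(n)>0$ with the following property. Let $(M,g_t)_{t\in[-r^2,0]}$ be a complete Ricci flow, and suppose that $m_0(B_0(x,s))\geq(1-\eps')\omega_ns^n$ for all $s\leq r$. Then $|\Rm|\leq(\eps' r)^{-2}$ on $B_t(x,\eps' r)$ for all $t\in[-(\eps'r)^2,0]$.
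\end{corollary}

The hypothesis follows from an almost Euclidean isoperimetric inequality in $B_0(x,r)$, so this is a backward version of \cite[Theorem 10.1]{Per}. By the injectivity radius estimate of \cite{CGT}, it also holds at a smaller scale under the hypotheses of \cite[Theorem 2.47]{BamB}. We thus recover Bamler's theorem without structure theory, and extend it to all complete flows.

\begin{corollary}[strong backward uniqueness]\label{cor_unique}
Let $(M,g_t)_{t\in[0,T]}$ be a complete Ricci flow of bounded curvature, such that $(M,g_T)$ or one of its covers has positive injectivity radius. If $(M,\tilde g_t)_{t\in[0,T]}$ is any complete Ricci flow with $\tilde g_T=g_T$, then $\tilde g_t=g_t$ for all $t\in[0,T]$. In particular, a complete Ricci flow that is flat at time $T$ is flat and static on $[0,T]$.
\end{corollary}

We do not know whether the assumption on the injectivity radius is necessary. For ancient flows we obtain the following, where $\mu$ is Perelman's entropy. Note that $\Theta_\infty$ equals the asymptotic volume ratio whenever the latter exists. For shrinking solitons, related rigidity results are due to Wang-Wang \cite{WW}.

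\begin{corollary}[ancient flows]\label{cor_ancient}
Let $(M,g_t)_{t\leq 0}$ be a complete Ricci flow, let $x\in M$, and set $\Theta_\infty=\limsup_{\sigma\to\infty}\Theta(x,\sigma)$. Then $\Theta(x,\sigma)\leq 1$ for all $\sigma>0$, and $e^{\mu(M,g_0,\tau)}\geq\Theta_\infty$ for all $\tau>0$. If $\Theta_\infty>1-\eps$, then the flow is the static Euclidean space.
\end{corollary}

\bigskip

The paper is organized as follows. Section \ref{sec_heat} collects basic facts about heat flow on complete Ricci flows, and Section \ref{sec_harnack} proves Perelman's Harnack inequality $P\leq 0$ in this setting. The statements in these two sections are known, and we include proofs to keep the paper self-contained. The main new step is in Section \ref{sec_loop}. Writing the conjugate heat kernel as $(4\pi\tau)^{-n/2}e^{-f}$, we consider
\begin{equation}
G_p=(4\pi\sigma p)^{-n/2}e^{-(1-p)f}\quad\textrm{at backward time }\tau=\sigma p(1-p).
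\end{equation}
As $p$ runs from $0$ to $1$, the time runs from $0$ to $-\sigma/4$ and back, while $G_p$ turns from a Dirac mass into the Gaussian in the definition of $\Theta$. Along the way,
\begin{equation}\label{eq_intro}
\partial_p(G_p\,dm)=\left(\sigma\Delta G_p+(P-\sigma p^2R)G_p\right)dm.
\end{equation}
So $G_p$ is a subsolution of a heat equation on a time-dependent manifold, and a lower bound for $R$ is all that is needed to control its mass. Varying an exponent along a heat flow goes back to Gross \cite{Gross}, and was used to obtain sharp constants in \cite{BCL}. In Section \ref{sec_reg}, we show that a region of high curvature makes $P$ negative by a definite amount, and hence causes a definite loss of Gaussian volume.

\bigskip

\section{Heat flow without curvature bounds}\label{sec_heat}

Let $(M,g_t)_{t\in I}$ be a complete Ricci flow on a compact interval $I$. We write $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$, and denote by $C$ constants that depend only on $n$. By Chen \cite[Corollary 2.3]{Chen}, we have
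\begin{equation}\label{eq_chen}
R\geq-\frac{n}{2(t-\min I)}.
\end{equation}

Fix $x\in M$ and consider the function $d(y,t)=d_t(x,y)$. If $b<b'$, then $g_t\to g_{t_0}$ uniformly on the compact ball $\bar B_{t_0}(x,b')$ as $t\to t_0$. So this ball contains $\bar B_t(x,b)$ for $t$ near $t_0$. It follows that $d$ is locally Lipschitz and proper on $M\times I$.

We use Perelman's distance estimates \cite[Lemma 8.3]{Per} in the following form. If $\Ric\leq(n-1)a^{-2}$ on $B_t(x,a)$, then at time $t$ we have
\begin{equation}\label{eq_dist}
\Box d\geq-2n/a\quad\textrm{on }\{d>a\}
\end{equation}
in the barrier sense. This means that near each such point there is a smooth function touching $d$ from above, whose gradient has length one and which satisfies the inequality at that point. Moreover, for almost every $t$ at which the same Ricci bound holds on both $B_t(x,a)$ and $B_t(y,a)$, we have
\begin{equation}\label{eq_dist2}
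\partial_td_t(x,y)\geq-4n/a.
\end{equation}

Let $a(t)>0$ be piecewise constant, such that $\Ric\leq(n-1)a(t)^{-2}$ on $B_t(x,a(t))$ for all $t\in I$. By properness, any sufficiently small constant has this property, and we take $a$ constant unless stated otherwise. Fix a smooth nonincreasing function $\psi$ that equals $1$ on $(-\infty,1]$, is positive on $(-\infty,2)$, and vanishes on $[2,\infty)$. We set
\begin{equation}\label{eq_cutoff}
\rho=d+2n\int_{\min I}^t\frac{ds}{a(s)},\qquad \varphi_\ell=\psi(\rho/\ell),\qquad\textrm{for }\ \ell>\max a+2n\int_I\frac{ds}{a(s)}.
\end{equation}
Then $\varphi_\ell$ has compact support, equals $1$ near $\{d\leq a\}$, and increases to $1$ as $\ell\to\infty$. By \eqref{eq_dist} we have $|\nabla\varphi_\ell|\leq C/\ell$ and $\Box\varphi_\ell^2\leq C/\ell^2$. Since $d_t$ is locally semiconcave away from $x$, the singular part of its Laplacian is nonpositive. Hence, for almost every $t$ and every locally Lipschitz function $Z\geq 0$ on $M$,
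\begin{equation}\label{eq_weak}
\B_t(Z):=\int_M\left(Z\,\partial_t\varphi_\ell^2+\la\nabla\varphi_\ell^2,\nabla Z\ra\right)dm_t\leq\frac{C}{\ell^2}\int_MZ\,dm_t.
\end{equation}
Note also that if $\Box^*u=0$, then
\begin{equation}\label{eq_Bu}
\frac{d}{dt}\int_M\varphi_\ell^2u\,dm_t=\B_t(u).
\end{equation}

Let $K(x,t;y,s)$, for $s<t$, be the minimal heat kernel, namely the increasing limit of the Dirichlet heat kernels of an exhaustion of $M$. It is smooth and positive, solves $\Box K=0$ in $(x,t)$ and $\Box^*K=0$ in $(y,s)$, satisfies the semigroup identity, and has mass at most one in $y$. Comparing with a Dirichlet kernel, we also have $\liminf_{s\nearrow t}(t-s)^{n/2}K(x,t;x,s)>0$. The following two facts are due to Kuwada-Philipowski \cite{KP} and, for closed flows, to Zhang \cite{Zha06}.

\begin{proposition}[mass and gradient estimate]\label{prop_heat}
The kernel $K(x,t;\cdot,s)$ has mass one. More precisely, for $a(\cdot)$ and $\ell$ as in \eqref{eq_cutoff} we have
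\begin{equation}\label{eq_conc}
\int_{B_s(x,2\ell)}K(x,t;y,s)\,dm_s(y)\geq1-\frac{C(t-s)}{\ell^2}.
\end{equation}
Moreover, if $\Box h=0$ and $|h|\leq 1$ for $t>s$, then $|\nabla h|^2\leq 1/(t-s)$.
\end{proposition}

\begin{proof}
Since $\varphi_\ell(x,t)=1$, the estimate \eqref{eq_conc} follows by integrating \eqref{eq_Bu} and using \eqref{eq_weak}.

For the gradient estimate we may assume that $h$ is smooth up to time $s$. Recall that $\Box|\nabla h|^2=-2|\nabla^2h|^2$ and $\Box h^2=-2|\nabla h|^2$. Thus, in the barrier sense,
\[
\Box\left((t-s)\varphi_\ell^2|\nabla h|^2+h^2\right)\leq\left(-1+(t-s)(\Box\varphi_\ell^2+8|\nabla\varphi_\ell|^2)\right)|\nabla h|^2 .
\]
For large $\ell$ the right hand side is negative wherever $\nabla h\neq0$. If the function on the left exceeded $1$, it would attain its maximum at a point with $t>s$ and $\nabla h\neq 0$, which is impossible. Now let $\ell\to\infty$.
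\end{proof}

\bigskip

\section{The Harnack inequality}\label{sec_harnack}

As before, let $(M,g_t)_{t\in I}$ be a complete Ricci flow. For a metric $g$, an open set $\Omega$ and $\tau>0$, let $\mu(\Omega,g,\tau)$ be the infimum of
\[
\W(g,w,\tau)=\int_M\left(\tau(4|\nabla w|^2+Rw^2)-w^2\log w^2-c_\tau w^2\right)dm
\]
over all $w\in C_c^\infty(\Omega)$ with $\int w^2dm=1$. Here $c_\tau=n+\tfrac n2\log(4\pi\tau)$. For $u=w^2=(4\pi\tau)^{-n/2}e^{-f}$, Perelman's Harnack quantity is
\begin{equation}\label{eq_P}
P=\tau(2\Delta f-|\nabla f|^2+R)+f-n.
\end{equation}
Equivalently,
\begin{equation}\label{eq_Pu}
\begin{aligned}
Pu&=\tau(-4w\Delta w+Rw^2)-w^2\log w^2-c_\tau w^2\\
&=\tau\left(|\nabla u|^2/u-2\Delta u+Ru\right)-u\log u-c_\tau u,
\end{aligned}
\end{equation}
where the first line also defines $Pu$ at zeros of $w$.

By a \emph{smooth domain} we mean a connected, relatively compact open set with smooth boundary. For such $\Omega$ the following holds, see \cite{Rot} and \cite[Section 2]{Wang}. The number $\mu(\Omega,g,\tau)$ is attained by a function $w\in C^2(\bar\Omega)$ that is smooth and positive in $\Omega$, vanishes on $\partial\Omega$, and satisfies $P=\mu(\Omega,g,\tau)$ in $\Omega$. Moreover, $\limsup_{\tau\to0}\mu(\Omega,g,\tau)\leq 0$.

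Given $t_1\in I$, we consider two types of solutions of $\Box^*u=0$ for $t<t_1$. Each comes with a function $\tau=\tau(t)$ and a constant $\lambda$.
\begin{enumerate}
\item[(K)] $u=K(x,t_1;\cdot,\cdot)$, with $\tau=t_1-t$ and $\lambda=0$.
\item[(M)] $u=\int K(z,t_1;\cdot,\cdot)w(z)^2dm_{t_1}(z)$, with $\tau=\tau_0+t_1-t$ and $\lambda=\mu(\Omega,g_{t_1},\tau_0)$. Here $\Omega$ is a smooth domain, $\tau_0>0$, and $w$ is the minimizer.
\end{enumerate}
In both cases $u$ has mass one. In case (M) it is continuous up to time $t_1$, where it equals $w^2$.

\begin{proposition}[Harnack inequality]\label{prop_harnack}
In both cases we have $P\leq\lambda$ for $t<t_1$.
\end{proposition}

For bounded curvature this is due to Perelman \cite[Section 9]{Per} and Wang \cite[Theorem 4.2]{Wang}, and it was extended to complete flows by Huang-Peng \cite{HP2}. In the proof below we kill the solution far out by a large potential $V$. This has the same effect as a fast decay of the volume measure, and so does no harm to the estimates. As in Li-Yau \cite{LY}, only a one-sided bound for the derivatives of $V$ is needed.

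\begin{proof}
We first treat case (M), and may assume that $I=[0,T]$ and $t_1=T$.

\emph{Step 1: the terminal data.} Let $w_j=\theta_j(w)\in C_c^\infty(\Omega)$, where $\theta_j$ is smooth and convex, vanishes near $0$, and has $\theta_j'=1$ on $[1/j,\infty)$. Then $0\leq w_j\leq w$, $w_j\to w$ and $\Delta w_j\geq\theta_j'(w)\Delta w$. Hence, by \eqref{eq_Pu} and dominated convergence,
\begin{equation}\label{eq_ej}
e_j:=\int_M\left((P-\lambda)w_j^2\right)_+dm_T\to0,
\end{equation}
where $P$ is computed from $w_j^2$.

\emph{Step 2: the potential.} Fix $\ell$ so large that $\bar\Omega\times\{T\}\subset\{\rho<\ell\}$. Choose $\zeta\in C_c^\infty(M\times I)$ with $0\leq\zeta\leq1$ and $\zeta=1$ near $\{\rho\leq2\ell\}$, and let $\Sigma$ be the support of its spacetime differential. Choose smooth functions $\chi,\chi_1\geq0$ with compact support in $\{\rho>2\ell\}$, such that $\chi=1$ on $\Sigma$ and $\chi_1=1$ on the support of $\chi$. Let $D$ be a smooth domain such that $D\times I$ contains all these supports. If $M$ is closed, we take $D=M$.

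Given $L\geq1$, let $V$ solve
\[
\Box V=-\tfrac12V^2+\Lambda\chi_1,\qquad V(\cdot,0)=L\chi(\cdot,0),\qquad V|_{\partial D}=0.
\]
Here $\Lambda\geq0$ is so large that $L\chi$ is a subsolution. Large constants are supersolutions, so $V$ exists and is smooth on $\bar D\times I$, with $V\geq L\chi\geq 0$.

Since $(\psi^{-2})'\geq0$ and $(\psi^{-2})''\leq C\psi^{-4}$, the function $\bar V=C_1\ell^{-2}\varphi_\ell^{-2}$ satisfies $\Box\bar V\geq-\frac12\bar V^2$ on $\{\rho<2\ell\}$ in the barrier sense, for a sufficiently large absolute constant $C_1$. It tends to infinity as $\rho\to2\ell$, so $V\leq\bar V$ by the maximum principle. Setting $\kappa=C_1\ell^{-2}$, we thus have
\begin{equation}\label{eq_V}
\Box V\geq-\tfrac12V^2,\qquad V\geq L\ \textrm{ on }\Sigma,\qquad V\leq\kappa\ \textrm{ on }\{\rho\leq\ell\}.
\end{equation}

\emph{Step 3: the killed solution.} Let $\hat u$ solve $(\Box^*+V)\hat u=0$ on $D\times I$, with $\hat u|_{\partial D}=0$ and $\hat u(T)=w_j^2$. Then $0\leq \hat u\leq u$. In this step, $C'$ denotes constants independent of $L$, and $o(1)$ refers to the limit $L\to\infty$. We have
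\[
\frac{d}{d\tau}\int V\hat u\,dm=\int(-\Box V-V^2)\hat u\,dm\leq-\frac12\int V^2\hat u\,dm,
\]
which gives the uniform estimates
\begin{equation}\label{eq_Vu}
\sup_t\int V\hat u\,dm_t\leq\kappa,\qquad \int_0^T\!\!\int V^2\hat u\,dm_t\,dt\leq2\kappa.
\end{equation}
Since $V\geq L$ on $\Sigma$, it follows that
\begin{equation}\label{eq_Sigma}
\iint_\Sigma\left((1+V)\hat u+\sqrt{\hat u}\right)dm_t\,dt=o(1).
\end{equation}
Testing the equation with $\zeta$, we also get
\begin{equation}\label{eq_mass}
\int\hat u\,dm_t\geq\int w_j^2\,dm_T-\kappa T-o(1).
\end{equation}

Let $f$ and $\hat P$ be computed from $\hat u$, and set $S=\Ric+\nabla^2f-g/2\tau$. For $V=0$, Perelman's identity \cite[Proposition 9.1]{Per} reads
\begin{equation}\label{eq_perelman}
(\partial_\tau-\Delta+2\la\nabla f,\nabla\,\cdot\,\ra)\hat P=-2\tau|S|^2.
\end{equation}
The potential adds $V$ to $\partial_\tau f$, and hence adds $V+2\tau(\Delta V-\la\nabla f,\nabla V\ra)$ to the right hand side. Consequently, $Y:=\hat P+\tau V-\lambda$ satisfies
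\[
(\partial_\tau-\Delta+2\la\nabla f,\nabla\,\cdot\,\ra)Y=-2\tau|S|^2+2V-\tau\Box V\leq-2\tau|S|^2+2V+\tfrac\tau2V^2.
\]
Let $F$ be smooth and convex, with $F=0$ on $(-\infty,0]$ and $F'\leq1$. Then
\begin{equation}\label{eq_kato}
\frac{d}{d\tau}\int\zeta^4F(Y)\hat u\,dm\leq\int\zeta^4F'(Y)\left(-2\tau|S|^2+2V+\tfrac\tau2V^2\right)\hat u\,dm+C'\int 1_\Sigma\,\zeta^2F(Y)\hat u\,dm.
\end{equation}
Since $\hat P=2\tau\,\mathrm{tr}\,S-\tau|\nabla f|^2-\tau R+f$, on $\Sigma$ we have $Y\leq C'(|S|+1+V+\log_+(1/\hat u))$. Together with $F(Y)\leq YF'(Y)$ and Young's inequality, this shows that the last term in \eqref{eq_kato} is at most
\[
2\tau\int\zeta^4F'(Y)|S|^2\hat u\,dm+C'\int1_\Sigma\left((1+V)\hat u+\sqrt{\hat u}\right)dm.
\]
We now integrate in time and let $F(Y)\to Y_+$. Using \eqref{eq_Vu} and \eqref{eq_Sigma}, for $t<T$ we obtain
\begin{equation}\label{eq_almost}
\int\zeta^4(\hat P-\lambda)_+\hat u\,dm_t\leq e_j+3\kappa(\tau_0+T)+o(1).
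\end{equation}
To justify the integration up to time $T$, where $\hat u$ has zeros, first add $\eta\beta$ to the terminal data. Here $0\leq\beta\in C_c^\infty(D)$ equals $1$ near the spatial projection of the support of $\zeta$. By the second line of \eqref{eq_Pu}, this increases $\hat P\hat u$ on the support of $\zeta(\cdot,T)$ by an amount that tends to zero uniformly with $\eta$. Then let $\eta\to0$ with $L$ fixed.

\emph{Step 4: passing to limits.} Take $\ell_j\to\infty$, and then $L_j$ so large that the terms $o(1)$ in \eqref{eq_mass} and \eqref{eq_almost} are at most $1/j$. For fixed $t<T$, the resulting solutions $\hat u_j\leq u$ have mass tending to one, so $\hat u_j\to u$ in $L^1$. By \eqref{eq_ej} and \eqref{eq_almost}, we have $(\hat P_j-\lambda)_+\hat u_j\to0$ in $L^1_{\mathrm{loc}}$. In the second line of \eqref{eq_Pu}, all terms except the first converge as distributions. For the first one we use
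\[
|\nabla\hat u_j|^2/\hat u_j\geq2\la X,\nabla\hat u_j\ra-|X|^2\hat u_j,\qquad X=\nabla\log u,
\]
where the right hand side converges to $|\nabla u|^2/u$ as a distribution. This gives $Pu\leq\lambda u$.

Finally, consider case (K). Choose smooth domains $\Omega_j$ shrinking to $x$, and then $\tau_j\to0$ with $\mu(\Omega_j,g_{t_1},\tau_j)\leq1/j$. The corresponding solutions of type (M) converge to $K(x,t_1;\cdot,\cdot)$ locally smoothly for $t<t_1$. Hence $P\leq0$.
\end{proof}

\bigskip

\section{Going back and forth in time}\label{sec_loop}

Let $u$ be of type (K) or (M), on a complete Ricci flow with $R\geq-C_0$, where $C_0\geq0$. Fix $\sigma>0$. For $p\in(0,1)$ we write $q=1-p$, and let $t(p)$ be the time at which $\tau=\sigma pq$. Whenever $t(p)\in I$ and $t(p)\leq t_1$, we consider at time $t(p)$ the function
\begin{equation}\label{eq_G}
G_p=(4\pi\sigma p)^{-n/2}e^{-qf}=c(p,\sigma)\,u^q,\qquad\textrm{where } c(p,\sigma)=q^{nq/2}(4\pi\sigma p)^{-np/2}.
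\end{equation}
We set
\[
\M(p)=\int_MG_p\,dm_{t(p)}\in(0,\infty],\qquad\omega(p)=e^{-\lambda p-C_0\sigma p^3/3}.
\]
On Euclidean space, and in case (K), $G_p$ is the heat kernel at time $\sigma p$.

\begin{proposition}[monotonicity]\label{prop_mono}
If $G_p$ is defined for all $p\in[p_0,p_1]\subset(0,1)$, then
\begin{equation}\label{eq_mono}
\omega(p_1)\M(p_1)+\sigma\int_{p_0}^{p_1}p^2\omega(p)\int_M(R+C_0)G_p\,dm_{t(p)}\,dp\leq\omega(p_0)\M(p_0).
\end{equation}
\end{proposition}

\begin{proof}
Since $\partial_\tau f=\Delta f-|\nabla f|^2+R-n/2\tau$ and $d\tau/dp=\sigma(1-2p)$, we have
\[
\frac{\partial_pG}{G}=f-n-\sigma q(1-2p)(\Delta f-|\nabla f|^2+R),\qquad\frac{\Delta G}{G}=-q\Delta f+q^2|\nabla f|^2.
\]
Using $\tau=\sigma pq$, this gives
\begin{equation}\label{eq_Geq}
(\partial_p-\sigma\Delta)G=\left(f-n+2\tau\Delta f-\tau|\nabla f|^2-\sigma q(1-2p)R\right)G=(P-\sigma q^2R)G.
\end{equation}
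Moreover, $\partial_p\,dm=\sigma(1-2p)R\,dm$ and $q^2-(1-2p)=p^2$, which yields \eqref{eq_intro}. If $M$ is closed, then \eqref{eq_mono} follows by integration and Proposition \ref{prop_harnack}. In general, we truncate $G$ and use an energy estimate to control the terms at infinity.

Set $\D=\partial_p-\sigma\Delta+\sigma q^2R-\lambda$. Then $\D G\leq0$ by \eqref{eq_Geq} and Proposition \ref{prop_harnack}. For $\eta>0$, the function $E(p)=\eta\,e^{(\lambda+\sigma C_0)p}$ satisfies $\D E\geq0$. Define a convex $C^{1,1}$ function $\xi$ by $\xi(s)=0$ for $s\leq1$ and $\xi'(s)=1-s^{-p_0}$ for $s\geq1$, and set
\[
Z=E\,\xi(s),\qquad s=G/E.
\]
Note that $Z$ increases to $G$ as $\eta\to0$. Since $\xi'\geq0$ and $\xi-s\xi'\leq0$, almost everywhere we have
\begin{equation}\label{eq_DZ}
\D Z=\xi'\,\D G+(\xi-s\xi')\,\D E-\sigma\xi''\frac{|\nabla G|^2}{E}\leq-\sigma\xi''\frac{|\nabla G|^2}{E}.
\end{equation}
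Because $(1+p_0)q\leq1$, on the set $\{s>1\}$ we have $s\leq s^{1+p_0}\leq s^{1/q}$. Hence
\begin{equation}\label{eq_Zu}
0\leq Z\leq C'u,\qquad E\,\frac{\xi'^2}{\xi''}\,1_{\{s>1\}}\leq C'u,
\end{equation}
where $C'$ may depend on $\eta$, but does not depend on the cutoff parameter $\ell$.

Let $\varphi=\varphi_\ell$, and write $t'=dt/dp=-\sigma(1-2p)$. From \eqref{eq_DZ} and the definition of $\B_t$ we get
\begin{multline*}
\frac{d}{dp}\int\varphi^2Z\,dm\leq\int\varphi^2(\lambda-\sigma p^2R)Z\,dm+t'\,\B_t(Z)\\
-2\sigma p\int\la\nabla\varphi^2,\nabla Z\ra\,dm-\sigma\int\varphi^2\xi''\frac{|\nabla G|^2}{E}\,dm.
\end{multline*}
Since $\nabla Z=\xi'\nabla G$, Young's inequality and \eqref{eq_Zu} bound the second line by
\[
4\sigma C'\int|\nabla\varphi|^2u\,dm\leq \frac{4\sigma CC'}{\ell^2}.
\]
The factor $t'$ changes sign, so we need a two-sided bound for $\B_t(Z)$. Applying \eqref{eq_weak} to the three nonnegative functions $u$, $Z$ and $C'u-Z$, we obtain
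\[
|\B_t(Z)|\leq C'\left(2C\ell^{-2}-\B_t(u)\right).
\]
Since $u$ has mass one at all times, \eqref{eq_Bu} shows that the integral of the right hand side over any time interval tends to zero as $\ell\to\infty$. The map $p\mapsto t(p)$ is monotone on either side of $p=1/2$, and so $\int_{p_0}^{p_1}|t'\,\B_t(Z)|\,dp\to0$.

We now multiply by $\omega$, integrate over $[p_0,p_1]$, and let $\ell\to\infty$. This gives \eqref{eq_mono} with $Z$ in place of $G$. Letting $\eta\to0$, the assertion follows by monotone convergence.
\end{proof}

In case (M), if $p_0<1/2$ solves $\sigma p_0(1-p_0)=\tau_0$, then $t(p_0)=t_1$, and H\"older's inequality gives
\begin{equation}\label{eq_start}
\M(p_0)\leq c(p_0,\sigma)\,m_{t_1}(\Omega)^{p_0}.
\end{equation}
Note that $c(p_0,\sigma)\to1$ as $p_0\to0$, locally uniformly in $\sigma$.

\begin{proposition}[values at the endpoints]\label{prop_ends}
Suppose that $[-\sigma/4,0]\subset I$, and let $u=K(x,0;\cdot,\cdot)$. Then $\liminf_{p\to1}\M(p)\geq\Theta(x,\sigma)$, and for all $p\in(0,1)$ we have
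\begin{equation}\label{eq_ends}
e^{-C_0\sigma/3}\,\Theta(x,\sigma)\leq\omega(p)\M(p)\leq1.
\end{equation}
\end{proposition}

\begin{proof}
Approximate $u$ by solutions of type (M), as at the end of the proof of Proposition \ref{prop_harnack}. For these we have $\lambda\leq1/j$, $p_0\to0$ and $m_0(\Omega_j)\to 0$. The upper bound in \eqref{eq_ends} then follows from \eqref{eq_mono}, \eqref{eq_start} and Fatou's lemma.

For the limit $p\to 1$ we integrate the Harnack inequality along curves, as in \cite[Section 9]{Per}. The inequality $P\leq0$ can be written as $\partial_\tau f+f/2\tau\leq\frac12(R-|\nabla f|^2)$. So along any curve $\gamma(\tau)$ we have
\[
\frac{d}{d\tau}\left(2\sqrt\tau f(\gamma(\tau),\tau)\right)\leq\sqrt\tau\,(R+|\gamma'|^2).
\]
Fix $y\in M$. Let $\gamma$ run along a minimizing $g_0$-geodesic from $x$ to $y$, affinely in the square root of the backward time, starting at $\tau_1$ and ending at $\tau$. With $C'$ depending on the flow near this geodesic, we get
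\[
2\sqrt\tau f(y,\tau)\leq2\sqrt{\tau_1}f(x,\tau_1)+\frac{(1+C'\tau)\,d_0(x,y)^2}{2(\sqrt\tau-\sqrt{\tau_1})}+C'\tau^{3/2}.
\]
By the on-diagonal lower bound for $K$, the value $f(x,\tau_1)$ stays bounded above as $\tau_1\to0$. Hence $\limsup_{\tau\to0}\tau f(y,\tau)\leq d_0(x,y)^2/4$. Since $qf=\tau f/\sigma p$, Fatou's lemma gives $\liminf_{p\to1}\M(p)\geq\Theta(x,\sigma)$. Together with \eqref{eq_mono}, this proves the lower bound in \eqref{eq_ends}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_vol}]
The inequality \eqref{eq_main} is contained in \eqref{eq_ends}. If $C_0=0$ and $\Theta(x,\sigma)=1$, then $\M\equiv1$ by \eqref{eq_ends}, so $R\equiv0$ by \eqref{eq_mono}. Since $\Box R=2|\Ric|^2$, the flow is static and Ricci-flat. By the equality case of Bishop's inequality, it is Euclidean space. The converse is clear.
\end{proof}

\bigskip

\section{Regularity}\label{sec_reg}

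In this section we show that high curvature in the recent past reduces the Gaussian volume. We normalize $\sigma=1$ by scaling. The first step is to bound the local entropy from below by $\log\Theta$.

\begin{proposition}[entropy versus volume]\label{prop_ent}
For every $\theta>0$ there is a $\delta=\delta(n,\theta)>0$ with the following property. Let $(M,g_t)_{t\in[-1,0]}$ be a complete Ricci flow with $R\geq-\delta$. Let $x\in M$, $t_1\in[-\delta,0]$ and $\tau_0\in(0,\delta]$, and let $\Omega\subset B_{t_1}(x,\delta)$ be a smooth domain with $m_{t_1}(\Omega)\leq1$. If $t_1<0$, assume in addition that
\begin{equation}\label{eq_near}
\int_{B_{t_1}(x,\delta)}K(x,0;y,t_1)\,dm_{t_1}(y)\geq1-\delta.
\end{equation}
Then
\begin{equation}
\Theta(x,1)\leq e^{\mu(\Omega,g_{t_1},\tau_0)}+\theta.
\end{equation}
\end{proposition}

\begin{proof}
By Theorem \ref{thm_vol}, we may assume that $\lambda:=\mu(\Omega,g_{t_1},\tau_0)\leq0$. Fix $p\in(1/2,1)$, and set $q=1-p$ and $s=-pq$. We write $o(1)$ for quantities that tend to zero as $\delta\to0$, at a rate depending only on $n$ and $p$. Let $\nu=K(x,0;\cdot,\cdot)$, and let $u$ be the solution of type (M) for $\Omega$ and $\tau_0$. We compare the two solutions at time $s$.

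We apply Proposition \ref{prop_ends} twice: once with $\sigma=1$, and once with exponent $q/2$ in place of $q$ and $\sigma=2p/(1-q/2)\leq2$. In both cases the relevant time is $s$, and we get
\begin{equation}\label{eq_nu}
\Theta(x,1)\leq(1+o(1))\,c(p,1)\int\nu^q\,dm_s,\qquad\int\nu^{q/2}\,dm_s\leq C(n,p).
\end{equation}

For $u$, define $\sigma$ by $\sigma pq=\tau_0+t_1-s$, so that again $t(p)=s$. Then $\sigma=1+o(1)$, and the number $p_0$ in \eqref{eq_start} is $o(1)$. Proposition \ref{prop_mono} and \eqref{eq_start} give
\begin{equation}\label{eq_u}
c(p,1)\int u^q\,dm_s\leq(1+o(1))\,e^{\lambda(p-p_0)}.
\end{equation}

Next, let $h$ be the heat flow, defined using $K$, of a function $h_s$ at time $s$ with $|h_s|\leq1$. By Proposition \ref{prop_heat}, the oscillation of $h(\cdot,t_1)$ on $B_{t_1}(x,\delta)$ is $o(1)$. By the semigroup identity and \eqref{eq_near}, both $\int h_s\nu\,dm_s$ and $\int h_su\,dm_s$ therefore equal $h(x,t_1)+o(1)$. Hence $\int|\nu-u|\,dm_s=o(1)$. Setting $b=q/(2-q)$, H\"older's inequality and \eqref{eq_nu} yield
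\[
\int\nu^q\,dm_s-\int u^q\,dm_s\leq\int(\nu-u)_+^q\,dm_s\leq\left(\int|\nu-u|\,dm_s\right)^{b}\left(\int\nu^{q/2}dm_s\right)^{1-b}=o(1).
\]
Combining this with \eqref{eq_nu} and \eqref{eq_u}, we obtain $\Theta(x,1)\leq e^{\lambda(p-p_0)}+o(1)$. Finally, $e^{\lambda k}-e^\lambda\leq(1-k)/k$ for all $\lambda\leq0$ and $k\in(0,1)$. So it suffices to choose first $p$ close to $1$, and then $\delta$ small.
\end{proof}

The second step is a gap statement that goes back to Perelman \cite[Section 10]{Per}, see also \cite{Wang}.

\begin{proposition}[curvature costs entropy]\label{prop_gap}
There are $A=A(n)<\infty$ and $\beta=\beta(n)>0$ with the following property. Let $(M,g_t)_{t\in[-1,0]}$ be a complete Ricci flow with $|\Rm|(y,0)=1$ and $|\Rm|\leq4$ on $B_0(y,A)\times[-1,0]$. Then there are $t\in[-1,0]$, $\tau\in(0,1]$ and a smooth domain $\Omega\subset B_0(y,A)$ with $\mu(\Omega,g_t,\tau)\leq-\beta$.
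\end{proposition}

\begin{proof}
Otherwise there are counterexamples with $A_i\to\infty$ and $\beta_i\to0$. We test the entropy at $t=0$ and $\tau=1$ with a multiple of a cutoff function of $B_0(y_i,1)$. By the Bishop-Gromov inequality, this gives $-\beta_i\leq C+\log m_0(B_0(y_i,1))$. So the injectivity radius at $y_i$ is bounded below \cite{CGT}. By Hamilton's compactness theorem \cite{Ham}, a subsequence converges smoothly to a complete flow $(N,h_t)_{t\in(-1,0]}$. It has $|\Rm|\leq4$, it is not flat at time $0$, and $\mu(N,h_t,\tau)\geq0$ for all $t$ and all $\tau\leq1$.

Let $u$ be a conjugate heat kernel of the limit based at time $0$, and let $\varphi=\varphi_\ell$. Since $\int\varphi^2u\,dm\leq1$, normalizing $\varphi\sqrt u$ shows that $\W(h_t,\varphi\sqrt u,\tau)\geq0$, where $\tau=-t$. On the other hand, integration by parts gives
\[
\W(h_t,\varphi\sqrt u,\tau)=\int\varphi^2Pu\,dm+\int\left(4\tau|\nabla\varphi|^2-\varphi^2\log\varphi^2\right)u\,dm.
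\]
The last integral tends to zero as $\ell\to\infty$, and $P\leq0$. Hence $P\equiv0$, and \eqref{eq_perelman} yields $\Ric+\nabla^2f=h/2\tau$. This says that $\partial_t(h/\tau)=\mathcal{L}_{\nabla f}(h/\tau)$. The field $\nabla f$ is complete, since $\nabla^2f$ is bounded on compact time intervals. So the metrics $h_t/\tau$ are all isometric, and $\tau\sup|\Rm|$ is constant in time. Letting $\tau\to0$, we see that the limit is flat, a contradiction.
\end{proof}

\bigskip

We can now prove the remaining results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm_reg}]
Let $\sigma=1$, and suppose that the conclusion fails. For $b,T>0$, consider the compact region and the number
\[
\mathcal{P}(b,T)=\{(y,t):-T\leq t\leq0,\ d_t(x,y)\leq b\},\qquad Q(b,T)=\max_{\mathcal{P}(b,T)}|\Rm|.
\]
The function $Q$ is continuous, and nondecreasing in both variables. Hence there is an $r<\sqrt\eps$ with $Q(r,r^2)=r^{-2}$.

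We use a variant of Perelman's point selection that keeps control of the curvature near $x$ at all intermediate times. Let $A$ and $\beta$ be as in Proposition \ref{prop_gap}. Set $A'=A+8n+2$, $r_j=2^{-j}r$ and $(b_0,T_0)=(r,r^2)$. Given $(b_j,T_j)$ with $Q(b_j,T_j)=r_j^{-2}$, consider the segment from $(b_j,T_j)$ to $(b_j+A'r_j,T_j+r_j^2)$. If $Q\leq4r_j^{-2}$ at its endpoint, we let $(b_{j+1},T_{j+1})$ be this endpoint and stop. Otherwise, we let $(b_{j+1},T_{j+1})$ be a point of the segment at which $Q=4r_j^{-2}=r_{j+1}^{-2}$, and continue. All the regions lie in the compact set $\mathcal{P}((1+2A')r,3r^2)$, so the process stops at some $j=k$. We have
\begin{equation}\label{eq_regions}
|\Rm|\leq r_j^{-2}\quad\textrm{on }\mathcal{P}(b_j,T_j),\qquad\textrm{for }0\leq j\leq k+1.
\end{equation}

Choose $(y,\bar t)\in\mathcal{P}(b_k,T_k)$ with $|\Rm|(y,\bar t)=r_k^{-2}$, and let $z\in B_{\bar t}(y,Ar_k)$. Consider times $t\in[\bar t-r_k^2,\bar t]$. As long as $d_t(x,z)\leq b_{k+1}-r_k$, we can apply \eqref{eq_dist2} with $a=r_{k+1}$. So going backwards, this distance increases by at most $8nr_k$ in total. By the choice of $A'$, it follows that
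\[
B_{\bar t}(y,Ar_k)\times[\bar t-r_k^2,\bar t]\subset\mathcal{P}(b_{k+1},T_{k+1}).
\]
After rescaling, Proposition \ref{prop_gap} provides $t_1\in[\bar t-r_k^2,\bar t]$, $\tau_0\leq r_k^2$ and a smooth domain $\Omega\subset B_{\bar t}(y,Ar_k)$ with
\[
\mu(\Omega,g_{t_1},\tau_0)\leq-\beta.
\]
Moreover, $|t_1|\leq3r^2$ and $\Omega\subset B_{t_1}(x,Cr)$, and the curvature bound gives $m_{t_1}(\Omega)\leq Cr^n$.

It remains to check \eqref{eq_near} when $t_1<0$. Define $a(t)=r_0$ on $[-T_0,0]$, and $a(t)=r_j$ on $[-T_j,-T_{j-1})$ for $1\leq j\leq k+1$. By \eqref{eq_regions} we have $|\Rm|\leq a(t)^{-2}$ on $B_t(x,a(t))$. Since $T_j-T_{j-1}\leq4r_j^2$, we also have $\int_{t_1}^0dt/a(t)\leq8r$. So for small $\eps$ we may apply \eqref{eq_conc} on $I=[t_1,0]$ with $\ell=\sqrt r$, and obtain
\[
\int_{B_{t_1}(x,2\sqrt r)}K(x,0;\cdot,t_1)\,dm_{t_1}\geq1-Cr.
\]

Set $\theta=(1-e^{-\beta})/2$. If $\eps=\eps(n)$ is small enough, then Proposition \ref{prop_ent} applies, and gives $\Theta(x,1)\leq e^{-\beta}+\theta=1-\theta$. For $\eps<\theta$ this contradicts the hypothesis.
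\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor_balls}, \ref{cor_unique} and \ref{cor_ancient}]
For Corollary \ref{cor_balls}, note that $R\geq-n/r^2$ on $[-r^2/2,0]$ by \eqref{eq_chen}. Let $\sigma=cr^2$, where $c=c(n)\leq\eps/n$ is so small that the Euclidean Gaussian of scale $\sigma$ has mass at least $1-\eps/4$ in the ball of radius $r$, even after subtracting its value at radius $r$. If $\eps'\leq\eps/2$, then the layer cake formula gives $\Theta(x,\sigma)\geq(1-\eps')(1-\eps/4)\geq1-\eps$. So Theorem \ref{thm_reg} applies, and the assertion follows if also $\eps'\leq\sqrt{c\eps}$.

For Corollary \ref{cor_unique}, we lift both flows to the cover, and may thus assume that $g_T$ has positive injectivity radius. Let $t_*$ be the smallest time such that $\tilde g_t=g_t$ on $[t_*,T]$, and suppose that $t_*>0$. The metric $g_{t_*}$ has bounded curvature and is uniformly equivalent to $g_T$, so it has positive injectivity radius by \cite{CGT}. By the Rauch comparison theorem, there is an $r\in(0,\sqrt{t_*})$ such that the volume hypothesis of Corollary \ref{cor_balls} holds at every point of $(M,\tilde g_{t_*})$. Hence $\tilde g$ has bounded curvature on $[t_*-(\eps'r)^2,t_*]$. By Kotschwar's theorem \cite{Kot}, quoted in the introduction, the two flows agree on this interval, contrary to the choice of $t_*$. If $\tilde g_T$ is flat, we apply this to the static flow $g_t=\tilde g_T$, whose universal cover is $\mathbb{R}^n$.

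For Corollary \ref{cor_ancient}, note that $R\geq0$ by \eqref{eq_chen}, so $\Theta\leq1$ by Theorem \ref{thm_vol}. Fix $\tau>0$ and a smooth domain $\Omega$. For large $\sigma$, Proposition \ref{prop_ent} applies with $t_1=0$ to the flow rescaled by $\sigma^{-1}$. This gives $\Theta_\infty\leq e^{\mu(\Omega,g_0,\tau)}$, and we take the infimum over $\Omega$. Finally, if $\Theta_\infty>1-\eps$, then Theorem \ref{thm_reg} applies along a sequence $\sigma\to\infty$, so the flow is flat and static. A complete flat manifold other than $\mathbb{R}^n$ has volume growth of order at most $r^{n-1}$, and hence $\Theta_\infty=0$. So the flow is the static Euclidean space.
\end{proof}

\bigskip

\end{document}
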